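# Saturation of echo cascades near Couette flow and generic failure of inviscid damping rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng and Masmoudi proved that perturbations of Couette flow that are small in a space slightly weaker than Gevrey 2 can become large, at a finite time, in a norm with 9000 streamwise derivatives. We show that the instability occurs in Gevrey 2 itself, with radius $c\sqrt\varepsilon$ at amplitude $\varepsilon$, and that it moves a fixed fraction of the enstrophy to arbitrarily high streamwise frequencies. We deduce that for generic finite-energy data in any class below Gevrey 2, every streamwise Sobolev norm of positive order is unbounded in time. For generic Sobolev data, the vertical velocity has no algebraic decay rate.

## 1. Introduction

A perturbation $U=(U^x,U^y)$ of the Couette flow $(y,0)$ on $\mathbb T\times\mathbb R$ satisfies
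$$\partial_t\omega+y\partial_x\omega+U\cdot\nabla\omega=0,\qquad U=\nabla^\perp\Delta^{-1}\omega. \tag{1.1}$$
By a solution we mean a real solution with $U\in C(\mathbb R;H^3)$. It is classical that solutions exist globally, are unique, keep any higher Sobolev regularity, and are bounded in $H^3$ on bounded time intervals in terms of their data. By the energy estimate and interpolation, the flow is continuous from $H^3$ to $H^2$.

The linearized equation conserves $\||\partial_x|^\sigma\omega\|_2$ and has Orr's decay rate $\|U^y(t)\|_2\lesssim t^{-2}\|\omega(0)\|_{H^2}$. We write $\|\omega\|_{\mathcal G^{\lambda,s}}=\|e^{\lambda|\nabla|^s}\omega\|_2$.

### Previous results

Bedrossian and Masmoudi [BM] proved nonlinear inviscid damping, with Orr's rates, for small localized data in $\mathcal G^{\lambda,s}$ with $s>1/2$. Ionescu and Jia [IJ] reached $s=1/2$ in a channel. For Sobolev data, damping holds on long finite time intervals [GL1]. Non-damping steady and traveling waves exist close to Couette flow in norms below $H^{3/2}$ [LZ, CL].

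To my knowledge, the strongest nonlinear instability theorem for (1.1) at high regularity is that of Deng and Masmoudi [DM]. Let $\mathcal G^*$ be the space with Fourier weight $\exp\big(|p|^{1/2}/\log^{60000}(2+|p|)\big)$. For every small $\varepsilon$ they construct a mean-zero datum with
$$\|\omega(0)\|_{\mathcal G^*}\le\varepsilon,\qquad \int(1+|y|)|\omega(0)|\le\varepsilon,\qquad \|\langle\partial_x\rangle^{9000}\omega(T)\|_2\ge\varepsilon^{-1}\ \text{ for some }T.$$
They leave open whether the growth can continue for infinite time and whether it is generic.

Infinite-time growth is known in related problems. Deng and Zillinger [DZ] proved it, without logarithmic loss, for a linearized problem. Y. Luo [Lu] proved it for Vlasov–Poisson at the Gevrey-3 threshold. Guo and X. Luo [GL2] proved it for Couette flow on $\mathbb R^2$, by a mechanism that uses the unbounded streamwise direction.

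### New results

Let $P_K$ be the projection onto the $x$-frequencies $\pm K$.

**Theorem 1.** *There are absolute constants $c,C,C_0,\varepsilon_0>0$ with the following property. For each $0<\varepsilon\le\varepsilon_0$ there is a solution $\bar\omega$ with*
$$\|\bar U(0)\|_2+\|e^{|\nabla|}\bar\omega(0)\|_2\le C\varepsilon,\qquad \|\bar U^y(t)\|_\infty\le C\varepsilon(1+t)^{-2}\quad(t\ge0).$$
*For every $T\ge3$ with $\varepsilon T\ge C_0\log T$ there is a solution $\omega$ such that*
$$\|(U-\bar U)(0)\|_2+\|e^{c|\nabla|/T}(\omega-\bar\omega)(0)\|_2\le e^{-c\varepsilon T}, \tag{1.2}$$
$$\int\omega(0)=0,\qquad\int(1+|y|)|\omega(0)|\le C\varepsilon, \tag{1.3}$$
*and, with $K=\lceil\varepsilon T/12\rceil$,*
$$\|P_K\omega(t)\|_2\ge c\varepsilon\quad\text{for }T-\varepsilon^{-1}\le t\le T,\qquad \|U^y(T)\|_2\ge c/T. \tag{1.4}$$

Fixing $\varepsilon$ and letting $T\to\infty$ recovers the theorem of [DM]. Theorem 1 improves it in three ways.

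* **The data have critical regularity.** Since $2\sqrt{\varepsilon|p|}\le |p|/T+\varepsilon T$, we have $\omega(0)\to\bar\omega(0)$ in $\mathcal G^{c\sqrt\varepsilon,1/2}$. Hence any threshold for uniform stability in $\mathcal G^{\lambda,1/2}$ is $O(\lambda^2)$ as $\lambda\to0$. Norm inflation from arbitrarily small data occurs for every weight $e^{o(\sqrt{|p|})}$.
* **The instability reaches full size.** The conserved norm $\|\omega\|_2$ is $O(\varepsilon)$, so the first bound in (1.4) is optimal up to a constant. It gives $\||\partial_x|^\sigma\omega(T)\|_2\to\infty$ for every $\sigma>0$, in place of $\sigma=9000$.
* **The time can be prescribed.** It can be as short as $C\varepsilon^{-1}\log(1/\varepsilon)$.

For the infinite-time results, let $\kappa$ be continuous on $[0,\infty)$, with $\kappa(r)\ge2\log(1+r)-O(1)$ and $\kappa(r)=o(\sqrt r)$ as $r\to\infty$. Let $X_\kappa\subset H^3$ be the Hilbert space of real divergence-free fields with
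$$\|U\|_{X_\kappa}^2=\|U\|_2^2+\|e^{\kappa(|\nabla|)}\omega\|_2^2<\infty .$$
This covers the Sobolev spaces, the Gevrey spaces with $s<1/2$, and $\mathcal G^*$.

**Theorem 2.** *For all data in a dense $G_\delta$ subset of $X_\kappa$,*
$$\limsup_{t\to\infty}t^{-\sigma'}\||\partial_x|^\sigma\omega(t)\|_2=\infty\quad\text{for all }0<\sigma'<\sigma,\qquad \limsup_{t\to\infty}t\|U^y(t)\|_2=\infty .$$
*If $\kappa(r)=O(r^s)$ with $0<s<1/2$, these data also satisfy*
$$\limsup_{t\to\infty} t^\alpha\|U^y(t)\|_2=\infty\quad\text{for all }\alpha>\frac{s}{1-s}.$$
*If $\kappa(r)=n\log(1+r)$ with $n\ge2$, they satisfy $\limsup_{t\to\infty}(\log t)^{\alpha}\|U^y(t)\|_2=\infty$ for all $\alpha>1$.*

**Theorem 3.** *If $\kappa(r)=O(r^s)$ with $0<s<2/5$, there are arbitrarily small data in $X_\kappa$ such that $\lim_{t\to\infty}\||\partial_x|^\sigma\omega(t)\|_2=\infty$ for every $\sigma>1/2$.*

Theorems 2 and 3 are proved by placing solutions from Theorem 1 far apart in $y$. Their data have finite energy, but we do not claim the moment bound (1.3) for them. Theorem 2 excludes decay rates. It does not assert that $U^y$ fails to tend to zero.

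### Method

The mechanism is the echo chain of [VMW, BM, DM, DZ]. As in [Be, DM], we insert a wave packet at an intermediate time, here about $T/3$, and solve in both time directions. The proof rests on two estimates.

1. There is a packet with prescribed final shape that grows at least like $e^{0.2\varepsilon t}$ on $[T/3,T]$ (Section 4).
2. Up to a loss of analytic radius and polynomial factors, no linear perturbation grows faster than $e^{0.38\varepsilon|t|}$ in either time direction (Section 5).

Since $2\cdot0.2>0.38$, quadratic errors remain smaller than the packet, as in the classical instability argument (see [BGS]). The same inequality shows that the packet remains exponentially small when evolved backward over a time $T/3$. No high-order nonlinear expansion is needed.

We also use a final-data construction in the spirit of [CM], ghost weights [Al, BM], Chemin's solution-dependent analytic radius [Ch], and a multiplier from [DM] in Section 7.2.

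## 2. Preliminaries

Put $\theta=10^{-4}$. We choose, in this order, small constants $\delta$, $a$, $\varepsilon_0$ and a large constant $C_0$. Constants $C,c$ are independent of $a,\varepsilon,T,C_0$ until these are fixed. In Sections 3 and 4 they are also independent of $\delta$.

We write $o(1)$ for a quantity that can be made as small as we wish by the choice of $\varepsilon_0$ and $C_0$. Since $\varepsilon^{-1}\le T\le e^{\varepsilon T/C_0}$, every fixed power of $T$ or $\varepsilon^{-1}$ is $e^{o(1)\varepsilon T}$.

Write
$$\omega(t,x+ty,y)=\int_{\mathbb Z\times\mathbb R} f(t,p)e^{ip\cdot(x,y)}dp .$$
For $p=(p_1,p_2)=(k,\eta)$ put
$$\xi_p=\eta-kt,\qquad|p|_t=(k^2+\xi_p^2)^{1/2},\qquad\langle p\rangle=1+|p|,\qquad m(p)=1+\frac{1+t}{|p|_t}.$$
In bilinear expressions we always have $p=q+r$. Note that
$$q\wedge r:=q_1r_2-q_2r_1=q\wedge p=p\wedge r=q_1\xi_r-\xi_qr_1.$$
Equation (1.1) becomes $\partial_tf=\frac12\mathcal B(f,f)$, where
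$$\mathcal B(g,h)(p)=\int B(q,r)g(q)h(r)\,dq,\qquad B=(r\wedge q)\big(|q|_t^{-2}-|r|_t^{-2}\big).$$
The kernel $B$ is symmetric. Since $\big||q|_t-|r|_t\big|\le|p|_t$,
$$\frac{|B|}{|p|_t}\le|q\wedge r|\Big(\frac1{|q|_t|r|_t^2}+\frac1{|q|_t^2|r|_t}\Big),\qquad m(p)|B|\le|q\wedge r|\Big(\frac{m(q)}{|r|_t^2}+\frac{m(r)}{|q|_t^2}\Big). \tag{2.1}$$

**Moments.** Vorticity is transported by an area-preserving flow. So on a time interval where $\int\|U^y\|_\infty dt\le1$, the moment $\int(1+|y|)^j|\omega|$ changes by a factor of at most $2^j$. If $\int\omega=0$, then
$$|f(p)|+|f(p)|/|p|_t\le C\int(1+|y|)|\omega|. \tag{2.2}$$

**A priori estimates.** The differential inequalities in Sections 3, 6 and 7 are justified by the Friedrichs scheme. One truncates the datum and the equation of the unknown being estimated to $|p|\le\Lambda$. All weighted norms are then finite and locally Lipschitz in time. Our estimates use only pointwise kernel bounds and skew-symmetry of transport, so they are uniform in $\Lambda$. The truncated velocities converge in $L^2$ to the smooth solution by the usual energy estimate, and the final bounds pass to the limit by Fatou's lemma.

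## 3. The background solution

Fix an even function $0\le\zeta\in C_c^\infty((-\delta,\delta))$ with $\int\zeta=1$. Put
$$F(r)=\frac\varepsilon\pi\mathbf 1_{|r_1|=1}\zeta(r_2),\qquad\|g\|_*=\int e^{30|r|}|g(r)|\,dr .$$

**Proposition 4.** *There is a solution $\bar f$ such that, for $t\ge0$,*
$$\|\langle r\rangle^4m\bar f\|_*\le C\varepsilon,\qquad\Big\|\frac{|r|}{|r|_t^2}\bar f\Big\|_*\le\frac{C\varepsilon}{(1+t)^2},\qquad\|\bar f-F\|_*\le\frac{C\varepsilon^2}{1+t}. \tag{3.1}$$
*Moreover $\int\bar\omega=0$, and*
$$\|\bar U(0)\|_2+\|e^{|\nabla|}\bar\omega(0)\|_2+\sup_{t\ge0}\int(1+|y|)|\bar\omega(t)|\le C_\delta\varepsilon.$$

*Proof.* Solve backward from $f(S)=F$, with $S$ large. The function
$$\Phi(t,p)=\Big(60-\frac{30}{1+t}\Big)|p|+4\min(|p|,t/2)$$
is subadditive in $p$ and increasing in $t$. Set
$$Y=\int e^\Phi\langle p\rangle^4m|f|,\qquad Z=\int e^\Phi\frac{|p|}{|p|_t^2}|f|,\qquad \bar Y(t)=\sup_{[t,S]}Y.$$

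For $r_1\ne0$ we have $1+t\le2\langle r\rangle|r|_t$. Hence $Y(S)\le C\varepsilon$, and the nonzero modes contribute at most $4Y(1+t)^{-2}$ to $Z$. If $p_1=0$, then $|q\wedge r|=|q_1||p|$, and (2.1) gives
$$|B|/|p|\le C\langle q\rangle^4\langle r\rangle^4(1+t)^{-3}.$$
The zero mode vanishes at time $S$. Integrating its equation, we obtain
$$Z\le C(\bar Y+\bar Y^2)(1+t)^{-2}. \tag{3.2}$$

By the symmetry of $B$,
$$Y'\ge\int e^{\Phi(q)}\langle q\rangle^4|f(q)|\Big[\partial_tm(q)+m(q)\partial_t\Phi(q)-16\int_{|r|\le|q|}m(p)|B|e^{\Phi(r)}|f(r)|dr\Big]dq,$$
where $\partial_t\Phi=30|q|(1+t)^{-2}+2\cdot\mathbf 1_{|q|>t/2}$.

Apply the second inequality in (2.1). Its first term contributes at most $m(q)|q|Z$ to the inner integral. For its second term, $\Gamma=|q\wedge r|m(r)/|q|_t^2$, there are three cases.

* If $q_1=0$, then $\partial_tm(q)=1/|q|$ and $\Gamma\le|r|m(r)\,\partial_tm(q)$.
* If $q_1\ne0$ and $|q|>t/2$, then $\partial_tm(q)\ge-m(q)$ and $\Gamma\le|r|_tm(r)/|q|_t\le\langle r\rangle m(q)$.
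* If $q_1\neq0$ and $|q|\le t/2$, then $t\ge2$ and $|q|_t\ge(1+t)/3$. Thus $\Gamma\le9|q||r|m(r)(1+t)^{-2}$, and
$$|\partial_tm(q)|=\frac{|q_1^2+\xi_q(q_1+q_2)|}{|q|_t^3}\le\frac{27|q|}{(1+t)^2}.$$

In each case the bracket is nonnegative as long as $\bar Y$ is below a small absolute constant. By continuity, $Y\le Y(S)\le C\varepsilon$ on $[0,S]$. Together with (3.2) and $\|\partial_tf\|_*\le YZ$, this proves (3.1) on $[0,S]$.

Since $\|U^y\|_\infty\le Z$, we have $\int(1+|y|)^2|\omega|\le C_\delta\varepsilon$ on $[0,S]$. Combining (2.2) with the bound on $Y(0)$ gives $\|U(0)\|_2+\|e^{|\nabla|}\omega(0)\|_2\le C_\delta\varepsilon$. As $S\to\infty$, a subsequence of the data $\omega(0)$ therefore converges in $L^1((1+|y|)dxdy)$ and in every $H^n$. By (2.2) the velocities also converge in $L^2$. The solution with the limiting datum has all the stated properties, by Fatou's lemma. ∎

This proves the claims about $\bar\omega$ in Theorem 1. From now on, $\mathcal Lg=\mathcal B(g,\bar f)$ denotes the linearized operator.

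## 4. A growing packet

Put
$$\eta_0=KT,\qquad t_l=\frac{\eta_0}{l+1/2},\qquad T_0=t_{3K}\in[T/4,T/3].$$
For $K\le l\le3K$ let $I_l=[t_l,t_{l-1})$ and $A_l=\varepsilon\eta_0/l^2$. The frequency $(l,\eta_0)$ has its critical time $\eta_0/l$ in $I_l$, and $A_l$ will be the gain of that echo. We have
$$\tfrac43-o(1)\le A_l\le12,\qquad\varepsilon|I_l|=A_l+o(1),\qquad[T-\varepsilon^{-1},T]\subset I_K .$$

Define
$$\beta_l=e^{-\varepsilon(T-t_l)/5},\qquad w_k=\exp\Big(-\frac{|k-K|}{100}-12\operatorname{dist}(k,[K,3K])\Big).$$
The concave function $\log A-A/5$ exceeds $0.021$ at $A=4/3$ and at $A=12$. Therefore, for $K<l\le3K$,
$$e^{1/4}\le\frac{\beta_{l-1}}{\beta_l},\qquad\frac{\beta_{l-1}w_{l-1}}{\beta_lw_l}\le e^{-1/100}A_l. \tag{4.1}$$

### 4.1. A scale of norms

Let $d(\eta)=|\eta-\eta_0|/K$. For integers $0\le n\le K/8$ put
$$\|u\|_{(n)}=\max_{j\le n}\int e^{nd}|\partial_\eta^ju|\,d\eta.$$
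All indices below are restricted to this range, and all constants are independent of $n$.

Let $M_k(t,\eta)=|(k,\eta)|_t^{-2}$ and $M_k^0(t)=M_k(t,\eta_0)$. For $k\ge K/2$ and all real $t$,
$$\begin{aligned}\|v*u\|_{(n)}&\le\|e^{|\cdot|}v\|_{L^1}\|u\|_{(n)},&\|\zeta*u-u\|_{(n)}&\le C\delta\|u\|_{(n+1)},\\ \|(\eta-\eta_0)u\|_{(n)}&\le2K\|u\|_{(n+1)},&\|M_ku\|_{(n)}&\le CM_k^0\|u\|_{(n+1)}.\end{aligned} \tag{4.2}$$
The first three follow from Young's inequality, the mean value formula and Leibniz's rule. For the last, note that $|(k,\eta)|_t\ge K/2$, so $M_k\le(1+2d)^2M_k^0$. Factoring $M_k^{-1}$ into its two complex linear factors gives
$$|\partial_\eta^iM_k|\le(i+1)!\,(2/K)^iM_k\le C\,i!\,(4/K)^ie^dM^0_k .$$
Now use Leibniz's rule and $\sum_i\binom ji i!(4/K)^i\le\sum_i(4n/K)^i\le2$.

Let $\mathcal K=\mathbb Z\cap[K/2,4K]$, and let $\Pi$ be the restriction to $k\in\mathcal K$. For families $g=(g_k(t,\eta))_{k\in\mathcal K}$ and $S$ defined for $t\in[T_0,t_{K-1})$, put
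$$\|g\|_{\mathcal X_n}=\max_{k,l}\sup_{t\in I_l}\frac{\|g_k(t)\|_{(n)}}{\beta_lw_k},\qquad\|S\|_{\mathcal Y_n}=\max_{k,l}\int_{I_l}\frac{\|S_k(t)\|_{(n)}}{\beta_lw_k}dt .$$

### 4.2. The model operator

For $t\in I_l$ define $(\mathcal L_0g)_{l\pm1}=\pm R_lg_l$, with all other components zero, where
$$R_l(t,\eta)=\frac{\varepsilon\eta_0}\pi\Big(M_l(t,\eta)+\frac1{|I_l|}\int_{\mathbb R\setminus I_l}M_l(s,\eta)ds\Big).$$
Since $\int_{\mathbb R}M_l\,dt=\pi/l^2$, we have $\int_{I_l}R_l\,dt=A_l$ for every $\eta$. By (4.2), the norm of $R_l$ from index $n+1$ to index $n$ has integral at most $C$ over $I_l$.

**Lemma 5.** *If $\varepsilon\le\delta$, then $\|(\Pi\mathcal L-\mathcal L_0)g\|_{\mathcal Y_n}\le C\delta\|g\|_{\mathcal X_{n+2}}$.*

*Proof.* Write $r=(j,r_2)$ and $\bar f_j=\bar f(t,j,\cdot)$. The contribution of $g_k$ to $(\mathcal Lg)_{k+j}$ is
$$j\bar f_j*(\eta M_kg_k)-(r_2\bar f_j)*(kM_kg_k)-\frac{j\bar f_j}{|r|_t^2}*(\eta g_k)+\frac{r_2\bar f_j}{|r|_t^2}*(kg_k).$$
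By (3.1), the first two kernels have $L^1(e^{|r_2|}dr_2)$ norm at most $C\varepsilon e^{-20|j|}$. The last two have norm at most $C\varepsilon T^{-2}e^{-20|j|}$. Since $w_k\le e^{13|j|}w_{k+j}$, the sums over $j$ converge.

We estimate the operator norms by (4.2) and integrate over $I_l$. The last two terms contribute at most $C\varepsilon\eta_0T^{-2}|I_l|\le C\varepsilon$. So do the first two when $k\ne l$, because then $M_k^0\le4/t^2$.

Let $k=l$, and recall that $\int M_l^0dt\le\pi/K^2$. The second term contributes $O(\varepsilon/K)$. In the first term we make three replacements:

* replacing $\eta$ by $\eta_0$ costs $O(\varepsilon/K)$;
* replacing $\bar f$ by $F$ costs $O(\varepsilon^2/K)$;
* replacing convolution with $\zeta$ by the identity costs $O(\delta)$.

What remains is $\pm\frac{\varepsilon\eta_0}\pi M_lg_l$ in the modes $l\pm1$. Outside $I_l$ we have $|\eta_0-ls|\ge T/8$, so $\int_{\mathbb R\setminus I_l}M_l^0\,ds\le C/\eta_0$. The correction term in $R_l$ therefore costs $O(\varepsilon)$. ∎

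**Lemma 6.** *Given $u$ and $S$, the problem*
$$\partial_tg=\mathcal L_0g+S,\qquad g_K(t_K)=u,\qquad g_k(T_0)=0\quad(k\ne3K)$$
*has a solution $g=\mathcal S(u,S)$ with $\|g\|_{\mathcal X_n}\le C(\|u\|_{(n+2)}+\|S\|_{\mathcal Y_{n+2}})$.*

*Proof.* Normalize the sum in parentheses to be $1$, and let $x_l=g_l(t_l)$. On $I_l$ we have $g_l(t)=x_l+\int_{t_l}^tS_l$. The operator $\mathcal L_0$ does not feed the mode $l-1$ before time $t_l$. So the problem reduces to the recurrence
$$x_{l-1}=-A_lx_l+z_l,\qquad z_l=\int_{T_0}^{t_{l-1}}S_{l-1}\,dt-\int_{I_l}R_l(t)\int_{t_l}^tS_l(s)\,ds\,dt,$$
for $K<l\le3K$.

By the first inequality in (4.1), $\|z_l\|_{(n+1)}\le C\beta_lw_l$. Solve for $x_{K+1},\dots,x_{3K}$, starting from $x_K=u$. The second inequality in (4.1) gives
$$\frac{\|x_l\|_{(n+1)}}{\beta_lw_l}\le e^{-1/100}\frac{\|x_{l-1}\|_{(n+1)}}{\beta_{l-1}w_{l-1}}+C .$$
As $\beta_Kw_K\ge c$, these ratios are bounded.

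Let $g$ be the solution with $g_{3K}(T_0)=x_{3K}$. Then $\|\mathcal L_0g\|_{\mathcal Y_n}\le C$. Integrating the equation from $T_0$ and summing the geometric series in $\beta_l$ finishes the proof. ∎

### 4.3. Iteration

**Proposition 7.** *If $\delta$ is small enough, there is $G=(G_k)_{k\in\mathcal K}$ with $G_k(T_0)=0$ for $k\ne3K$ such that*
$$\|G\|_{\mathcal X_5}\le C,\qquad\|\partial_tG-\Pi\mathcal LG\|_{\mathcal Y_3}\le e^{-6K},\qquad\int_{|\eta-\eta_0|\le1}|G_K(t,\eta)|d\eta\ge\tfrac12\quad(t\in I_K).$$

*Proof.* Let $u(\eta_0+z)=(\sin z/z)^2e^{-z^2/K}$. Then $\int_{|\eta-\eta_0|\le1}u\ge1$. If $x$ is real, $1\le n\le K/8$ and $|z-x|=n$, then
$$|\sin z/z|^2\le C^{n+1}(1+|x|)^{-2},\qquad e^{n|x|/K}|e^{-z^2/K}|\le e^{3n^2/K}\le e^n .$$
Cauchy's estimate on these circles gives $\|u\|_{(n)}\le C^{n+1}$.

Define
$$g^{(0)}=\mathcal S(u,0),\qquad g^{(i+1)}=\mathcal S\big(0,(\Pi\mathcal L-\mathcal L_0)g^{(i)}\big).$$
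For $i\le i_*=\lfloor K/40\rfloor$ we have $4i+7\le K/8$. Lemmas 5 and 6 then give
$$\|g^{(i)}\|_{\mathcal X_5}\le C(C\delta)^i\|u\|_{(4i+7)}\le C'(C'\delta)^i$$
with an absolute constant $C'$.

Put $G=\sum_{i\le i_*}g^{(i)}$. Its residual is $-(\Pi\mathcal L-\mathcal L_0)g^{(i_*)}$, which has $\mathcal Y_3$ norm at most $C(C'\delta)^{K/40}$. On $I_K$ we have $g^{(0)}_K=u$, so $\|G_K(t)-u\|_{L^1}\le C\delta$. All the claims follow for small $\delta$. ∎

We now fix $\delta$.

## 5. An upper bound for the growth rate

In this section $t\ge T_*:=\varepsilon^{5/6}T$. In particular $t\ge\varepsilon^{-1/6}\ge1/\theta$. For $p=(k,\eta)$ define
$$D=\frac{\varepsilon t|k|}{\pi|p|_t^2},\qquad E=\frac{\varepsilon t}{|p|_t},\qquad N=\frac\pi\varepsilon D+E,\qquad[p]_t=\frac{|k|/\varepsilon+|\xi_p|}t .$$
Call $p$ *resonant* at time $t$ if $k\ne0$ and $|\xi_p|\le\theta t$. Let $\iota(t,p)$ be the indicator of this condition. The weights for the two time directions are
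$$W^\pm(t,p)=1+250\int_{s>0,\ \pm(s-t)>0}e^{-\frac38\varepsilon|s-t|}\,\iota(s,p)\frac{\varepsilon t|k|}{\pi|p|_s^2}\,ds,\qquad V^\pm=W^\pm+\frac E{10}.$$

**Proposition 8.** *For either sign, $W=W^\pm$ and $V=V^\pm$ satisfy*
$$1\le W(p)\le1+C\mathbf 1_{k\ne0}/[p]_t,\qquad V\le Cm, \tag{5.1}$$
$$V(p)|B|\le CN(q)V(r)(1+[r]_t)+CN(r)V(q)(1+[q]_t). \tag{5.2}$$
*There is an absolute constant $C_1$ such that*
$$\pm\partial_tV(q)+\int V(q+r)|B(q,r)|e^{\theta|r|}|\bar f(r)|dr\le\Big(0.38\,\varepsilon+\frac{C_1}t+\frac{C_1\varepsilon|q|}{t^2}\Big)V(q)-D(q). \tag{5.3}$$

*Proof of (5.1).* Let $k\ne0$. Since
$$\int_{\mathbb R}\frac{\varepsilon t|k|}{\pi|p|_s^2}ds=\frac{\varepsilon t}{|k|}, \tag{5.4}$$
we have $W-1\le C\varepsilon t/|k|$.

We also have $W-1\le Ct/|\xi_p|$. Indeed, where $|k||s-t|\le|\xi_p|/2$ we use $|k|/|p|_s^2\le1/|\xi_p|$ and integrate the exponential. Elsewhere the exponential is at most $C|k|/(\varepsilon|\xi_p|)$, and we use (5.4). These two bounds, with $t[p]_t\ge|p|_t$, prove (5.1).

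*Proof of (5.2).* By (2.1),
$$V(p)|B|\le|q\wedge r|\Big(\frac{W(p)+E(q)}{|r|_t^2}+\frac{W(p)+E(r)}{|q|_t^2}\Big). \tag{5.5}$$
The identities $q\wedge r=q_1\xi_r-\xi_qr_1=q_1\xi_p-\xi_qp_1$ give
$$|q\wedge r|/|q|_t^2\le N(q)\min([r]_t,[p]_t).$$
Combine this with (5.1), and argue symmetrically for the other term in (5.5).

*Proof of (5.3).* For $k\neq0$ we have $|p|\le|\xi_p|+2|k|t$ and $t\le|\xi_p|+|p|$. So (5.1) implies
$$(W(p)-1)|p|\le C(t+\varepsilon t^2),\qquad W(p)\le C\big(1+\varepsilon\min(t,|p|)\big). \tag{5.6}$$
Call a quantity *harmless* if it is at most $C(\varepsilon^2+t^{-1}+\varepsilon|q|t^{-2})V(q)$. We insert (5.5) into the integral and use (3.1) throughout.

*(i) The terms with $|r|_t^{-2}$.* By (5.6),
$$|q\wedge r|W(p)\le|r|\big(|q|+Ct+C\varepsilon t^2\big).$$
Also $|q\wedge r|E(q)\le10|r||q|V(q)$. Both terms are harmless.

*(ii) The term with $E(r)$.* Since $|q\wedge r|\le|q_1||r|_t+|q|_t|r_1|$, it is at most $\pi D(q)+E(q)|r|m(r)/t$. It contributes $C\varepsilon D(q)$ plus a harmless term.

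*(iii) The term $|q\wedge r|W(p)/|q|_t^2$, for $q$ not resonant.* If $|\xi_q|>\theta t$, it is harmless as in (i). If $q_1=0$, it equals $|r_1|W(p)/|q|$. By (5.6) it then contributes at most $C\varepsilon^2+C\varepsilon/|q|=C\varepsilon^2+CE(q)/t$, which is harmless.

*(iv) The same term, for $q$ resonant.* Now
$$\frac{|q\wedge r|}{|q|_t^2}\le\frac\pi\varepsilon D(q)\big((1+\theta)|r_1|+\theta|r_2|\big).$$
By (5.6), the part $\bar f-F$ contributes at most $C\varepsilon D(q)$. The part $F$ contributes at most
$$(1+2\theta)e^{2\theta}D(q)\int\big(W(p')+W(p'')\big)\zeta(r_2)\,dr_2,$$
where $p'=q+(1,r_2)$ and $p''=q+(-1,r_2)$.

At time $t$ we have $\xi_{p'}/t\le-(1-2\theta)$ and $\xi_{p''}/t\ge1-2\theta$. The function $s\mapsto p_2/s-p_1$ is monotone in the same direction for $p'$ and $p''$. Their resonant times therefore lie on opposite sides of $t$, and at most one of $W(p')$, $W(p'')$ exceeds $1$.

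Suppose one of these two frequencies, with first component $k$, is resonant at time $s$. Then $|k||s-t|\ge(1-2\theta)t-\theta s$, which implies $|k||s-t|\ge(1-4\theta)t$. With $z=\varepsilon t/|k|$, (5.4) gives
$$W(p')+W(p'')\le2+250\,z\,e^{-\frac38(1-4\theta)z}\le2+\frac{250\cdot8}{3e(1-4\theta)}<247.4 .$$
So $F$ contributes at most $248D(q)$.

Finally, differentiation gives
$$\pm\partial_tW\le-250\,\iota D+\big(\tfrac38\varepsilon+t^{-1}\big)W,\qquad|\partial_tE|\le E/t+\pi D .$$
Up to harmless terms, the left side of (5.3) is thus at most
$$\tfrac38\varepsilon V-2\iota D+(\pi/10+C\varepsilon)D .$$
Since $|q_1|t\le|q|+|\xi_q|$, the quantity $(1-\iota)D$ is harmless. This proves (5.3) for small $\varepsilon$. ∎

## 6. The nonlinear solution on $[T_0,T]$

Set
$$g^a(t,p)=a\varepsilon\big(G(t,p)+\overline{G(t,-p)}\big).$$
Let $f$ be the solution with $f(T_0)=\bar f(T_0)+g^a(T_0)$. This datum is real and its velocity lies in every $H^n$. We show that $f$ is the solution claimed in Theorem 1.

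Put $g=f-\bar f$ and $h=g-g^a$. Then $h(T_0)=0$ and
$$\partial_th=\mathcal Lh+\tfrac12\mathcal B(g,g)-\mathcal R,\qquad\mathcal R=\partial_tg^a-\mathcal Lg^a .$$
Let $V=V^+$. For a function $\tau(t)\in[0,\theta/4]$, chosen below, and any weight $Z$, write
$$\varphi(t,p)=C_1\varepsilon\Big(\frac1t-\frac1T\Big)|p|+\tau(t)[p]_T,\qquad\|h\|_Z=\int Ze^\varphi|h|\,dp .$$
The function $\varphi$ is subadditive in $p$, and $\varphi\le\theta|p|$. We also have
$$[p]_t\le4\big(1+\varepsilon(T-t)\big)[p]_T. \tag{6.1}$$

**Bounds for the packet.** Let $b(t)=e^{-0.195\,\varepsilon(T-t)}$. On $I_l$ let $\nu(t)=\varepsilon+\varepsilon\eta_0M_l^0(t)$, so that $\int_{I_l}\nu\le C$. We claim that
$$\|g^a\|_{V(1+[\cdot]_t)}\le Ca\varepsilon b,\qquad\|g^a\|_N\le Cab\nu,\qquad\int_{T_0}^T\|\mathcal R\|_Vdt\le a\varepsilon e^{-5K}. \tag{6.2}$$

The weights are even and $\mathcal L$ is a real operator, so it suffices to estimate $G$. For $k\in\mathcal K$ we have
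$$V\le C,\qquad N\le C(1+\eta_0e^dM^0_k),\qquad[p]_T\le1+|k-K|+d,$$
$$\varphi\le C\varepsilon^2(T-t)+\theta(1+|k-K|+d)\le K/100+d .$$
For $t\in I_l$ we also have $\beta_l\le e^{-\varepsilon(T-t)/5}$, and $\eta_0M_k^0\le C$ when $k\neq l$. The first two bounds in (6.2) now follow from (6.1) and $\|G\|_{\mathcal X_5}\le C$.

By Proposition 7, $\partial_tG-\Pi\mathcal LG$ has time-integrated norm at most $Ce^{-5.99K}$. For $(1-\Pi)\mathcal LG$, observe that if $q_1\in\mathcal K$ and $q_1+r_1\notin\mathcal K$, then $w_{q_1}\le e^{-6K+12|r_1|}$. By (2.1) and (5.1),
$$V(p)|B|\le CT^3\big(1+d(q_2)\big)\big(|r||r|_t^{-2}+|r|m(r)\big).$$
So (3.1) bounds this contribution by $T^Ce^{-5.99K}$. This proves (6.2).

**The error estimate.** By (5.2) and (5.3),
$$\frac d{dt}\|h\|_V+\|h\|_D\le\Big(0.38\,\varepsilon+\frac{C_1}t\Big)\|h\|_V+\tau'\|h\|_{V[\cdot]_T}+C\|g\|_N\|g\|_{V(1+[\cdot]_t)}+\|\mathcal R\|_V .$$
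Define $\tau$ by
$$\tau(T_0)=\theta/4,\qquad\tau'=-C_2\big(1+\varepsilon(T-t)\big)\|g\|_N .$$
At the level of the Friedrichs scheme, the right side is Lipschitz in $\tau$. By (6.1), for a large absolute constant $C_2$ the term with $\tau'$ absorbs $C\|g\|_N\|h\|_{V[\cdot]_t}$.

Consider the maximal interval starting at $T_0$ on which $\tau\ge0$ and $\|h\|_V\le a\varepsilon b$. There, by (6.2), the remaining nonlinear terms are at most
$$Ca\varepsilon b\|g\|_N\le Ca\varepsilon\|h\|_N+Ca^2\varepsilon b^2\nu .$$
We have $\varepsilon N\le\pi D+10\varepsilon V$ and $C_1/t=o(1)\varepsilon$. For small $a$ it follows that
$$\frac d{dt}\|h\|_V+\frac\theta2\varepsilon\|h\|_N\le0.385\,\varepsilon\|h\|_V+Ca^2\varepsilon b^2\nu+\|\mathcal R\|_V .$$

The function $b^2$ grows at rate $0.39\,\varepsilon$. Since $|I_l|\ge1/\varepsilon$, we have $\int_{T_0}^te^{-0.005\,\varepsilon(t-s)}\nu(s)ds\le C$. Since $\varepsilon T\le12K$, we have $e^{0.385\,\varepsilon t-5K}\le e^{-0.3K}b(t)^2\le ab(t)^2$. Grönwall's inequality gives
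$$\|h(t)\|_V+\varepsilon\int_{T_0}^t\|h\|_N\,ds\le Ca^2\varepsilon\,b(t)^2. \tag{6.3}$$
Consequently $\int_{T_0}^t\|g\|_N\,ds\le Cab(t)$. An integration by parts then gives $\theta/4-\tau(t)\le Ca$.

Fix $a$ small. Both bootstrap assumptions improve, so (6.3) holds on all of $[T_0,T]$.

**Proof of (1.4).** For $T-\varepsilon^{-1}\le t\le T$, Proposition 7, (3.1) and (6.3) give
$$\int_{|\eta-\eta_0|\le1}|f(t,K,\eta)|d\eta\ge\tfrac12a\varepsilon-Ca^2\varepsilon-C\varepsilon e^{-30K}\ge\tfrac14a\varepsilon .$$
By Cauchy–Schwarz, $\|P_K\omega(t)\|_2\ge c\varepsilon$. At $t=T$ these frequencies satisfy $|\xi_p|\le1$. The multiplier that recovers $U^y$ has modulus $K/|p|_T^2\ge1/(2K)$ there. Hence $\|U^y(T)\|_2\ge c\varepsilon/K\ge c/T$. ∎

## 7. The nonlinear solution on $[0,T_0]$

We now solve $\partial_tg=\mathcal Lg+\frac12\mathcal B(g,g)$ backward from $T_0$.

### 7.1. The interval $[T_*,T_0]$

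Put
$$\rho(t)=\frac\theta T+2C_1\varepsilon\Big(\frac1{T_*}-\frac1t\Big)\in\Big[\frac\theta T,\frac{2\theta}T\Big],\qquad Y(t)=\int V^-e^{\rho|p|}|g|\,dp .$$
At time $T_0$ only the modes $\pm3K$ are present. For $k=3K$ we have $\rho|p|\le3\theta K+d$ and $w_{3K}=e^{-K/50}$. Thus
$$Y(T_0)\le C\varepsilon\beta_{3K}\le e^{-2\varepsilon T/15}.$$

Since $N\le20V^-/\varepsilon$, (5.2) bounds the nonlinear contribution to $-Y'$ by
$$T^CY\int(1+|p|)V^-e^{\rho|p|}|g|\,dp .$$
Half of $\rho'|p|$ absorbs the term $C_1\varepsilon|p|/t^2$ in (5.3). As long as $Y\le e^{-\varepsilon T/300}$, the other half absorbs the part of the nonlinear contribution containing $|p|$, and the rest is at most $Y/t$. So $-Y'\le(0.38\,\varepsilon+C/t)Y$. Since $T_0\le T/3$,
$$Y(t)\le T^C\exp\Big(\frac{0.38}3\varepsilon T-\frac2{15}\varepsilon T\Big)=T^Ce^{-\varepsilon T/150}\le e^{-\varepsilon T/200}. \tag{7.1}$$
This closes the bootstrap on $[T_*,T_0]$.

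Let $v=U-\bar U$. Write $\hat v(p)$ for its Fourier transform at $(k,\xi_p)$, so that $|\hat v|=|g|/|p|_t$. Because $V^-\ge E/10$,
$$\int e^{\theta|p|/T}|\hat v|\,dp\le T^CY.$$
In particular $\int_{T_*}^{T_0}\|U^y\|_\infty dt\le1$.

The bound $\|G_{3K}(T_0)\|_{(3)}\le C$ implies $|(\omega-\bar\omega)(T_0)|\le C\varepsilon(1+|y|)^{-3}$. This difference has mean zero. Hence $\int\omega=0$ and $\int(1+|y|)|\omega(T_*)|\le C\varepsilon$. By (2.2), $|\hat v(T_*)|\le1$.

### 7.2. The interval $[0,T_*]$

On this interval the transport term must be treated by skew-symmetry, so we work in $L^2$. Put
$$Q=\varepsilon^{-1/3},\qquad\mu(p)=\frac{|p|_t}{(Q^2k^2+\xi_p^2)^{1/2}}\in[Q^{-1},1],$$
$$\varrho(t)=\frac\theta{4T}\Big(1-\frac1{2(1+t)}\Big),\qquad J(p)=\langle p\rangle^3e^{\varrho\langle p\rangle}.$$
Define
$$H=\int\mu^2J^2|\hat v|^2=\int\frac{J^2|g|^2}{Q^2k^2+\xi_p^2},\qquad H_1=\int\langle p\rangle\mu^2J^2|\hat v|^2 .$$
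By (7.1) and $|\hat v(T_*)|\le1$, we have $H(T_*)\le e^{-\varepsilon T/250}$.

Differentiate the second expression for $H$. The factor $J^2$ gives $2\varrho'H_1$. The denominator gives at most $H/Q$ in absolute value. With $\mathcal M$ the Fourier multiplier $\mu J$, the derivative of $g$ gives a constant multiple of
$$\operatorname{Re}\big\langle\mathcal Mv,\ \mathcal M(v\cdot\nabla\bar U+\bar U\cdot\nabla v+v\cdot\nabla v)\big\rangle .$$

*The first term.* Since $J(p)\le J(q)J(r)$, Young's inequality and (3.1) bound it by $CQ\varepsilon H$.

*The second term.* By skew-symmetry it equals $\operatorname{Re}\langle\mathcal Mv,[\mathcal M,\bar U\cdot\nabla]v\rangle$. The kernel of $\bar U\cdot\nabla$ has modulus $|q\wedge r||\bar f(r)|/|r|_t^2$. The function $\mu$ is $Q$-Lipschitz in $k/|p|_t$, so
$$|\mu(p)-\mu(q)|\le2Q|r|_t/|q|_t .$$
The mean value theorem gives
$$|J(p)-J(q)|\le C|r|J(r)J(q)\big(\langle q\rangle^{-1}+\varrho\big).$$
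Use $|q\wedge r|\le|q|_t|r|_t$ with the first bound and $|q\wedge r|\le|q||r|$ with the second. The commutator kernel is then at most
$$C\mu(q)J(q)\,J(r)|\bar f(r)|\Big(Q^2+(1+\varrho\langle q\rangle)\frac{|r|^2}{|r|_t^2}\Big).$$
Since $\langle q\rangle\le(\langle p\rangle\langle q\rangle\langle r\rangle)^{1/2}$, this term is at most $CQ^2\varepsilon H+C\varepsilon\varrho(1+t)^{-2}H_1$.

*The third term.* Let $q$ denote the larger input frequency. The derivative costs at most $(1+t)\langle q\rangle$, and
$$\langle q\rangle J(p)\le C\langle p\rangle^{1/2}\langle q\rangle^{1/2}J(q)e^{\varrho\langle r\rangle}.$$
Also $\int e^{\varrho\langle r\rangle}|\hat v|\,dr\le CQH^{1/2}$. So this term is at most $CQ^3TH^{1/2}H_1$.

Altogether,
$$-H'\le C\varepsilon^{1/3}H-\Big(2\varrho'-\frac{C\varepsilon\varrho}{(1+t)^2}-CQ^3TH^{1/2}\Big)H_1 .$$
We have $2\varrho'\ge\varrho(1+t)^{-2}\ge cT^{-3}$. So the parenthesis is nonnegative as long as $H\le e^{-\varepsilon T/400}$. Since $\varepsilon^{1/3}T_*=\varepsilon^{1/6}\varepsilon T$, a continuity argument gives $H\le e^{-\varepsilon T/300}$ on $[0,T_*]$.

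At $t=0$ we have $|g|=|p||\hat v|$ and $\varrho=\theta/(8T)$, so (1.2) follows. Since $\|v\|_\infty\le CQH^{1/2}$, we also have $\int_0^{T_*}\|U^y\|_\infty dt\le1$, which gives (1.3). Theorem 1 is proved. ∎

## 8. Infinite time

**Lemma 9.** *Let $U,U'$ be solutions with data in $X_\kappa$, and let $U^R$ be the solution with datum $U(0,x,y)+U'(0,x,y-R)$. Let $Z\in X_\kappa$, and let $\mathsf A$ be a Fourier multiplier bounded from $H^1$ to $L^2$. As $R\to\infty$,*
$$\|U^R(0)-Z\|^2_{X_\kappa}\to\|U(0)-Z\|^2_{X_\kappa}+\|U'(0)\|^2_{X_\kappa},$$
*and, uniformly on bounded time intervals,*
$$\|\mathsf AU^R(t)\|_2^2\to\|\mathsf AU(t)\|_2^2+\|\mathsf AU'(t)\|_2^2 .$$

*Proof.* The first claim holds because translates converge weakly to zero.

By Galilean invariance, $U'_R=U'(t,x-Rt,y-R)$ is a solution. The sum $U+U'_R$ solves the velocity equation with the force $U\cdot\nabla U'_R+U'_R\cdot\nabla U$. Over a compact time interval the orbits of $U$ and $U'$ are compact in $H^3$. So this force tends to zero in $L^2$, and $\langle\mathsf AU,\mathsf AU'_R\rangle\to0$, both uniformly in time.

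The energy estimate gives $U^R-U-U'_R\to0$ in $L^2$. Interpolation with the uniform $H^3$ bound gives convergence in $H^1$. ∎

Call $(\varepsilon,T)$ *admissible* if it satisfies the hypotheses of Theorem 1 and
$$\sup_{r\ge0}\big(\kappa(r)-cr/T\big)\le c\varepsilon T/2,$$
with $c$ as in that theorem. After increasing $C_0$, we have $e^{-c\varepsilon T/2}\le\varepsilon$. The solution attached to an admissible pair therefore satisfies $\|U(0)\|_{X_\kappa}\le C_\kappa\varepsilon$.

The supremum above is $o(T)$ in general. It is $O(T^{s/(1-s)})$ if $\kappa=O(r^s)$, and $O(\log T)$ in the Sobolev case. So the following choices are admissible for all large $T$:

* **(a)** any fixed $\varepsilon\le\varepsilon_0$;
* **(b)** $\varepsilon T=T^{\alpha'}$ with $s/(1-s)<\alpha'<1$, if $\kappa=O(r^s)$;
* **(c)** $\varepsilon T=C_n\log T$ with $C_n$ large, if $\kappa=n\log(1+r)$.

**Proof of Theorem 2.** Take $Z\in X_\kappa$, $\gamma>0$, and an admissible pair with $\varepsilon\le\gamma$. Add to $Z$, one after another, $\lfloor\gamma^2/\varepsilon^2\rfloor$ distant translates of the datum from Theorem 1. By Lemma 9 and (1.4), we obtain a datum within $2C_\kappa\gamma$ of $Z$ whose solution satisfies
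$$\||\partial_x|^\sigma\omega(T)\|_2\ge\frac{c\gamma}2\Big(\frac{\varepsilon T}{12}\Big)^\sigma,\qquad\|U^y(T)\|_2\ge\frac{c\gamma}{2\varepsilon T}. \tag{8.1}$$

Let $\mathcal N(t)$ be one of the quantities whose upper limit appears in Theorem 2. It is lower semicontinuous in the datum. So for each integer $j\geq2$, the set
$$O_j=\{U(0)\in X_\kappa:\ \mathcal N(t)>j\text{ for some }t>j\}$$
is open.

By (8.1), $O_j$ is also dense. For the first two quantities use (a), taking $\varepsilon$ small and then $T$ large. For the third use (b) with $\alpha'<\alpha$. For the fourth use (c).

By monotonicity it suffices to consider rational exponents. Baire's theorem finishes the proof. ∎

**Proof of Theorem 3.** Take $T_1$ large and set
$$\varepsilon_j=\frac{T_j^{-1/3}}{\log T_j},\qquad T_{j+1}=T_j+\varepsilon_j^{-1},\qquad K_j=\lceil\varepsilon_jT_j/12\rceil .$$
These pairs are admissible because $s/(1-s)<2/3$. The intervals $\mathcal I_j=[T_j-\varepsilon_j^{-1},T_j]$ cover $[T_1,\infty)$. Moreover
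$$\sum_j\varepsilon_j^2=\sum_j\varepsilon_j^3(T_{j+1}-T_j)\le C\int_{T_1}^\infty\frac{dT}{T\log^3T},$$
which tends to zero as $T_1\to\infty$.

Start from $U^{(0)}=0$. Obtain $U^{(j)}(0)$ by adding to $U^{(j-1)}(0)$ a distant translate of the datum attached to $(\varepsilon_j,T_j)$. By Lemma 9 we can choose the translations inductively so that
$$\|U^{(j)}(0)-U^{(i)}(0)\|^2_{X_\kappa}\le2C_\kappa^2\sum_{i<l\le j}\varepsilon_l^2\qquad(0\le i<j),$$
$$\min_{t\in\mathcal I_i}\|P_{K_i}\omega^{(j)}(t)\|_2>c\varepsilon_i/2\qquad(1\le i\le j).$$

The data converge in $X_\kappa$, and the limit is as small as we wish. By continuity of the flow, the limiting solution satisfies
$$\||\partial_x|^\sigma\omega(t)\|_2\ge\tfrac c2K_i^\sigma\varepsilon_i\ge c_\sigma T_i^{(2\sigma-1)/3}(\log T_i)^{-1-\sigma}\qquad(t\in\mathcal I_i).$$
The right side tends to infinity when $\sigma>1/2$. ∎
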